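# Gromov–Witten cycles over number fields need not be tautological

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Pandharipande's speculation that, for a smooth projective variety over $\overline{\mathbb Q}$, the virtual class of the space of stable maps pushes forward to a tautological class in the Chow ring of the moduli space of curves. The counterexamples are rational fourfolds, and no insertions are used. For every sufficiently large $g$, the push-forwards span an infinite-dimensional space of cycles on $\overline M_g$, even modulo algebraic equivalence. The obstruction comes from Heegner cycles attached to Ramanujan's cusp form.

## 1. Introduction

A smooth projective variety $X$ determines *Gromov–Witten cycles*
$$\Omega^X_{g,n,\beta}(\alpha)=\pi_*\big(\mathrm{ev}^*\alpha\cap[\overline M_{g,n}(X,\beta)]^{\rm vir}\big)\in \mathrm{CH}^*(\overline M_{g,n})_{\mathbb Q},\qquad \alpha\in \mathrm{CH}^*(X^n).$$
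For $n=0$ we write $\Omega^X_{g,\beta}$. A basic question is whether these cycles lie in the tautological ring $R^*(\overline M_{g,n})$, which is finite-dimensional.

They do for toric varieties and homogeneous spaces [GP1]. The analogous statement holds for relative maps to $\mathbb P^1$ [FP]. Molcho–Ranganathan [MoR] and Holmes–Schwarz [HS] proved it for toric contact cycles, which led to the case of logarithmic maps to toric varieties [RU]. The strongest results are due to Maulik–Ranganathan [MaR]. They treat all toric pairs, and complete intersections in products of projective spaces with ambient insertions. They present this as evidence for the following statement, which goes back to Pandharipande [P, Question 2].

**Chow Speculation** ([MaR, Introduction]). *If $X$ is defined over $\overline{\mathbb Q}$, then $\pi_*[\overline M_{g,n}(X,\beta)]^{\rm vir}$ is tautological.*

The hypothesis on the field is there to exclude the known obstruction, which comes from transcendental zero-cycles. We show that the speculation is false, and that no finite-dimensional enlargement of the tautological ring can repair it. Write $A^*(Z)$ for cycles with rational coefficients modulo **algebraic** equivalence.

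**Theorem A.** *There are smooth projective rational fourfolds $X_d$ over $\overline{\mathbb Q}$, indexed by the primes $d\ge5$, with the following properties.*

1. *For all but finitely many $d$, and for every sufficiently large $g$ (depending on $d$), some $\Omega^{X_d}_{g,\beta}$ is not algebraically equivalent to a tautological class.*
2. *For every sufficiently large $g$, the classes $\Omega^{X_d}_{g,\beta}$, as $d$ and $\beta$ vary, span an infinite-dimensional subspace of $A^*(\overline M_g)$.*

*For odd $g$, both statements also hold for $X_d\times(\mathbb P^1)^m$. Thus the Chow Speculation fails in every dimension at least four.*

The arithmetic input disproves the version with insertions already in dimension one. Let $\rho=e^{2\pi i/3}$ and $\mathcal E_d=\mathbb C/\mathbb Z[d\rho]$. On $\mathcal E_d\times\mathcal E_d$, let $D$ be the graph of $d\rho$ minus the graph of $d\bar\rho$. Put $\mathrm{Alt}=\sum_{\sigma\in S_{11}}\mathrm{sgn}(\sigma)\sigma$ and
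$$\mathfrak z_d=\mathrm{Alt}\;\Omega^{\mathcal E_d}_{1,11,1}\big(D^{\times5}\times[0]\big)\in A^6(\overline M_{1,11}).$$

**Theorem B.** *For any infinite set of primes $d$, the classes $\mathfrak z_d$ span an infinite-dimensional space.*

The obstruction is invisible in cohomology. Our results therefore do not decide the cohomological conjecture of Levine–Pandharipande [LP]. They also leave open the Chow Speculation without insertions in dimension at most three.

**Method.** Theorem B is proved by Schoen's method for Heegner cycles [Scho], developed further in [BDLP, Li]. Those papers work with level structure, and we give the argument needed in level one.

The main work is to remove the insertions. The fourfold $X_d$ contains five disjoint divisors fibred over elliptic curves. Rational curves link these divisors in a loop whose holonomy is complex multiplication. We restrict $\Omega^{X_d}_{g,\beta}$ to boundary strata with a factor $\overline M_{1,11}$, as in [GP2], and integrate over the other factors. Elliptic tails produce idempotents of quantum cohomology that single out the five divisors. Four-valent rational vertices pass from one divisor to the next. Going round the loop produces the insertion $D$. The idempotents are constructed in the spirit of Bayer's work on blow-ups [Ba].

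We use the standard axioms of Gromov–Witten theory, including the splitting axiom in Chow groups [BM, Be1]. We also use the product formula [Be2], which says that the Gromov–Witten cycles of a product are the products of those of the factors.

## 2. Proof of Theorem B

Let $\mathcal K^\circ$ be the tenth fibre power of the universal elliptic curve over $Y_1(5)$, and let $\mathcal K$ be a smooth projective compactification over $\mathbb Q$.

Let $\mathcal E/\overline{\mathbb Q}$ be an elliptic curve with $\operatorname{End}\mathcal E=\mathbb Z[d\rho]$, normalized by the action on the tangent space. Define $D\subset\mathcal E^2$ as above. The group $S_{11}$ acts on $\mathcal E^{10}=\mathcal E^{11}/\mathcal E$. For each of the 24 points $P\in\mathcal E$ of order five, place $\mathrm{Alt}(D^{\times5})$ in the fibre of $\mathcal K$ over $(\mathcal E,P)$. Let $y(\mathcal E)$ be the sum of these cycles. It has integer coefficients, depends only on the isomorphism class of $\mathcal E$, and satisfies
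$$\sigma\, y(\mathcal E)=y(\sigma\mathcal E)\qquad\text{for }\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q(\rho)).$$

The space $\overline M_{1,11}(\mathcal E,1)$ is the Fulton–MacPherson blow-up of $\mathcal E^{11}$. It is smooth of the expected dimension, and its locus $\mathrm{ev}_{11}=0$ is the fibre of $\overline M_{1,11}\to\overline M_{1,1}$ over $\mathcal E$. Resolve $X_1(5)\times_{\overline M_{1,1}}\overline M_{1,11}$ and its birational map to $\mathcal K$, changing nothing over $Y_1(5)$. The resulting correspondence sends $\mathfrak z_d$ to $y(\mathcal E_d)$. So it suffices to prove the theorem for $y(\mathcal E_d)\in A^6(\mathcal K)$.

Ramanujan's cusp form $\Delta$ gives a holomorphic $11$-form $\omega=\Delta(z)\,dz\,dw_1\cdots dw_{10}$ on $\mathcal K$. If a subgroup $\Lambda\subset\mathbb C$ contains its periods, then integration over bounding chains defines
$$\mathrm{AJ}:\mathrm{CH}^6(\mathcal K)_{\rm hom}\to\mathbb C/\Lambda .$$
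Here cycles and homology are integral. This map vanishes on algebraically trivial cycles.

**Lemma 2.1.** *One can choose $\Lambda$ discrete, and an integer $m_0>0$, both independent of $d$ and $\mathcal E$, with the following property. If $\mathcal E=\mathbb C/(\mathbb Z+\mathbb Z\tau)$, then $m_0y(\mathcal E)$ is homologous to zero and*
$$\mathrm{AJ}(m_0y(\mathcal E))=\pm24\cdot11!\,m_0\,J(\tau),\qquad J(\tau)=\Big(\frac{d\sqrt3}{\operatorname{Im}\tau}\Big)^5\int_\tau^{i\infty}\Delta(z)(z-\tau)^5(z-\bar\tau)^5dz .$$

*Proof.* Let $\Lambda_0$ be generated by the integrals $\int_0^{i\infty}\Delta(z) z^n\,dz$ for $0\le n\le10$. These are imaginary for even $n$ and real for odd $n$. Those of the same parity have rational ratios [Ma], so $\Lambda_0$ is discrete. Every path between cusps is a sum of $SL_2(\mathbb Z)$-translates of $(0,i\infty)$. Hence $\Lambda_0$ contains the integral of $\Delta(z)P(z)\,dz$ between any two cusps, for $P\in\mathbb Z[z]$ of degree at most $10$.

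A class $v\in H_{10}(\mathcal E^{10},\mathbb Z)$, transported to the fibre over $z$, has period $P_v(z)=\int_vdw_1\cdots dw_{10}$. This is a polynomial of the kind just described. Transporting $v$ round a loop with monodromy $\gamma\in\Gamma(5)$ gives a chain with boundary $\gamma v-v$. Moving the path to the cusps shows that the integral of $\omega$ over this chain is
$$\pm\int_\tau^{i\infty}\Delta\,P_{\gamma v-v}\,dz \pmod{\Lambda_0},\tag{1}$$
with a universal sign. Chains inside a fibre contribute nothing.

Every class in $H_{11}(\mathcal K^\circ,\mathbb Q)$ is built from such chains, so the periods of $\omega$ on $\mathcal K^\circ$ lie in $\mathbb Q\Lambda_0$. The kernel of $H^{11}(\mathcal K,\mathbb Q)\to H^{11}(\mathcal K^\circ,\mathbb Q)$ has no $(11,0)$ part, so $\omega$ lies in a complementary rational Hodge structure. Hence its periods on $\mathcal K$ also lie in $\mathbb Q\Lambda_0$. They generate a finitely generated group, so together with $\Lambda_0$ they generate a discrete group $\Lambda$.

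The class of $\mathrm{Alt}(D^{\times5})$ lies in the sign-isotypic sublattice $\mathbb L\subset H_{10}(\mathcal E^{10},\mathbb Z)$. The sign part of $H^*(\mathcal E^{11})$ is
$$\bigoplus_{j\le2}\mathrm{Sym}^{11-j}H^1\otimes\wedge^j(H^0\oplus H^2),$$
which has no $SL_2$-invariants. Thus the $\Gamma(5)$-coinvariants of $\mathbb L$ form a finite group. Let $m_0$ be its order. Then $m_0\mathrm{Alt}(D^{\times5})$ bounds, and (1) computes its Abel–Jacobi invariant.

It remains to find the period polynomial. The class of $D$ in $H_1\otimes H_1$ is $\pm(1\otimes\delta\tau-\tau\otimes\delta)$, where $\delta=d\sqrt{-3}$. Its period is a real quadratic polynomial that vanishes at $\tau$ and has leading coefficient $\pm d\sqrt3/\operatorname{Im}\tau$. Since $dw_1\cdots dw_{10}$ transforms by the sign character, $\mathrm{Alt}$ multiplies periods by $11!$. ∎

Fix two primes $p_1,p_2$ that are inert in $\mathbb Q(\rho)$ and of good reduction for $\mathcal K$. Choose Frobenius elements $\phi_1,\phi_2\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q(\rho))$ at these primes.

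**Lemma 2.2.** *There is an integer $m_1>0$ with the following property. If $y\in\mathrm{CH}^6(\mathcal K_{\overline{\mathbb Q}})_{\rm hom}$ is fixed by $\phi_1,\phi_2$ and vanishes in $A^6(\mathcal K)$, then $m_1\mathrm{AJ}(y)=0$.*

*Proof.* Algebraically trivial cycles form a divisible group. So $y=y_0+y_1$, with $y_0$ torsion and $y_1$ algebraically trivial.

Bloch's map sends homologically trivial torsion cycles to the Galois module $\mathcal J=H^{11}(\mathcal K,\mathbb Z(6))\otimes\mathbb Q/\mathbb Z$. It is Galois equivariant [ACV, Prop. A.22], and it agrees up to sign with the Griffiths Abel–Jacobi map [Bl, Prop. 3.7]. Let $\mathcal J_{\rm alg}$ be the image of the algebraically trivial torsion cycles. The image of $y_0$ in $\mathcal J/\mathcal J_{\rm alg}$ determines $\mathrm{AJ}(y)$, and it is fixed by both $\phi_i$.

Let $\chi_i$ be the characteristic polynomial of $\phi_i$ on $H^{11}(\mathcal K,\mathbb Q_l(6))$, for $l\ne p_i$. By the Weil conjectures, $\chi_i(1)$ is a rational number independent of $l$, and it is nonzero because the weight is $-1$. By Cayley–Hamilton, its numerator kills the $\phi_i$-invariants in the $l$-primary part of $\mathcal J/\mathcal J_{\rm alg}$. Take $m_1$ to be the absolute value of the product of the two numerators. ∎

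Now suppose that infinitely many $y(\mathcal E_d)$ span a finite-dimensional space. Let $\sigma$ be a Frobenius element at a prime $\mathfrak p$ of $\mathbb Q(\rho)$ above the split prime $7$. Some power $\sigma^m$, with $m\geq1$, fixes a finite spanning set. Therefore $y(\mathcal E_d)-y(\sigma^m\mathcal E_d)$ vanishes in $A^6(\mathcal K)$ for all these $d$.

Discard $d=7,p_1,p_2$. We use the theory of complex multiplication [C, §§9, 11]. The primes $p_i\mathbb Z[\rho]$ split completely in the ring class field of conductor $d$, so $\phi_1$ and $\phi_2$ fix both cycles. Moreover $\sigma^m\mathcal E_d$ has lattice $\bar{\mathfrak p}^m\cap\mathbb Z[d\rho]=7^m\mathbb Z+(d\rho-b)\mathbb Z$ for some integer $b$. Put $\tau=d\rho$ and $\tau'=(d\rho-b)/7^m$. The two lemmas give
$$24\cdot11!\,m_0m_1\big(J(\tau)\pm J(\tau')\big)\in\Lambda .$$
The prefactors in $J(\tau)$ and $J(\tau')$ do not depend on $d$. As $\operatorname{Im}\tau\to\infty$, the absolute value of the integral in $J(\tau)$ is asymptotic to
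$$5!\,(2\pi)^{-6}(2\operatorname{Im}\tau)^5e^{-2\pi\operatorname{Im}\tau},$$
uniformly in $\operatorname{Re}\tau$. Since $\operatorname{Im}\tau'=7^{-m}\operatorname{Im}\tau$, the displayed element of $\Lambda$ is nonzero for large $d$ and tends to zero. This contradicts discreteness and proves Theorem B. ∎

## 3. A local model

Fix integers $a\ge b\ge1$. Let $Y_{a,b}$ be the blow-up, along the zero section, of the projective completion of $\mathcal O(-a)\oplus\mathcal O(-b)\to\mathbb P^1$. Let $\iota:F\to Y_{a,b}$ be the exceptional divisor, with ruling $\mathrm{pr}:F\to\mathbb P^1$ and fibre $\ell$. Let $x$ be the pull-back of the point class of $\mathbb P^1$, and put $N=F|_F$. Then $-N$ is ample, and
$$xN=-\mathrm{pt},\qquad N^2=\nu\,\mathrm{pt},\qquad \nu=a+b .$$
The map $\iota^*$ is surjective, so $\iota_*$ is injective.

The curves in $F$ are exactly the curves of degree zero on the nef divisor at infinity. Give such a curve class $\gamma$ the weight $s^{x\cdot\gamma}q^{-N\cdot\gamma}$, and give all other classes weight zero. Here $q$ is a nonzero element of an algebraically closed field $k$ of characteristic zero. This defines a quantum product $*$ over $k[[s]]$. It satisfies $y*\iota_*v=\iota_*(\iota^*y\circ v)$, where
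$$c\circ v=cv+\sum_{\gamma\ne0}s^{x\cdot\gamma}q^{-N\cdot\gamma}\,\mathrm{ev}_{3*}\big(\mathrm{ev}_1^*c\cdot \mathrm{ev}_2^*(Nv)\cap[\overline M_{0,3}(Y_{a,b},\gamma)]^{\rm vir}\big)$$
for $c,v\in H^*(F)$. On $\ker N=\{v:Nv=0\}$, which has rank two, $\circ$ is the cup product. Put
$$w=q^{-1}+q^{-2}(N+2\nu x)-2\nu q^{-3}\,\mathrm{pt}.$$

**Lemma 3.1.** *Over $k((\sqrt s))$ we have $H^*(F)=\ker N\oplus\langle u_+\rangle\oplus\langle u_-\rangle$, where each $\iota_*u_\pm$ is an idempotent spanning a one-dimensional ideal on which $F*$ is invertible. For some $\kappa$ with $\kappa^2=\pm q^{a+b}$,*
$$u_\pm=\frac w2\pm\frac{xw}{2\kappa\sqrt s}+O(\sqrt s),\qquad \theta_\pm:=\int_Fu_\pm=\mp\frac1{2\kappa q^2\sqrt s}-\frac{\nu}{q^{3}}+O(\sqrt s).\tag{2}$$

*Proof.* First set $s=0$. The two-pointed space in class $m\ell$ has virtual dimension $m+2$ and evaluates into the threefold $F\times_{\mathbb P^1}F$. So only $m=1$ contributes, and for a divisor class $c$,
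$$c\circ v=cv+q(c\cdot\ell)\,\mathrm{pr}^*\mathrm{pr}_*(Nv).$$
It follows that $x\circ v=xv$, and that $N\circ$ acts on $\langle w,xw\rangle$ as multiplication by $q-\nu x$. Also $Nw=q^{-1}N+\nu q^{-2}xN$ and $x*F=xF$. Hence $(Nw)\circ$ acts on this span as $(q^{-1}+\nu q^{-2}x)(q-\nu x)=1$.

Over $k[[s]]$, the operator $N\circ$ is therefore zero on $\ker N$ and invertible on the quotient. So $H^*(F)=\ker N\oplus M$, where $\iota_*M$ is the summand of the quantum ring on which $F*$ is invertible. This summand has a unit $\iota_*\tilde w$ with $\tilde w\equiv w \bmod s$. The elements $\tilde w$ and $x\circ\tilde w$ form a basis of $M$.

Next we compute $x*x$ to first order. It vanishes at $s=0$. By the divisor axiom, its coefficient of $s$ is
$$\iota_*S=\sum_{x\cdot\gamma=1}q^{-N\cdot\gamma}\,\mathrm{ev}_*[\overline M_{0,1}(Y_{a,b},\gamma)]^{\rm vir}.$$
The fibre of $Y_{a,b}\to\mathbb P^1$ is the toric Fano surface $\mathbb F_1$, with exceptional curve $\ell$ and ruling class $f$. The restriction of $\iota_*S$ to this fibre is $q^b$ times the Seidel element of the bundle, normalized by the section given by $\mathcal O(-b)$.

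Seidel elements are multiplicative in the cocharacter defining the bundle. On a toric Fano variety, the normalized Seidel element of the rotation about a toric divisor is the class of that divisor. (See [MT] and [GI, §§1–2].) Our Seidel element is therefore $\ell^{*b}*f^{*(a-b)}$. With our weights, the quantum ring of $\mathbb F_1$ has the character $\ell\mapsto q$, $f\mapsto-q$, $\mathrm{pt}\mapsto0$. Applying it shows that the $H^0$-component of $S$ is $\pm q^{a+b-1}$.

Thus $\iota_*S$ acts on $M/sM$ as $\pm q^{a+b}$ plus a nilpotent operator. It follows that $x\circ$ has characteristic polynomial $\xi^2-sc_1\xi-sc_0$ on $M$, with $c_0,c_1\in k[[s]]$ and $c_0(0)=\kappa^2=\pm q^{a+b}$. Its roots $x_\pm$ satisfy $x_++x_-=O(s)$ and $x_+-x_-=2\kappa\sqrt s\,(1+O(s))$. The elements
$$u_\pm=(x\circ\tilde w-x_\mp\tilde w)/(x_\pm-x_\mp)$$
have all the required properties. ∎

By (2), the ratio $\theta_+/\theta_-$ is congruent to $-1$ modulo $\sqrt s$ but is not equal to $-1$. In particular, it is not a root of unity.

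## 4. The fourfolds

### 4.1. Construction

Fix a prime $d\ge5$. Let $T=\mu_d^3/\mu_d$ act diagonally on $\mathbb P^2$, let $r$ be the cyclic shift of coordinates, and put $G=T\rtimes\langle r\rangle$. The group $G$ also acts faithfully on $E=\mathbb C/\mathbb Z[\rho]$. The shift $r$ acts by $\rho$, and $(e^{2\pi in_j/d})_{j=0,1,2}$ acts by translation by $(n_0+n_1\rho+n_2\rho^2)/d$.

Construct a $G$-surface $S$ from $\mathbb P^2$ in three steps.

1. Blow up the $3d$ points where $x_0^d+x_1^d+x_2^d=x_0x_1x_2=0$.
2. Blow up the three corners of the coordinate triangle, and then the six corners of the resulting hexagon. This gives a cycle of twelve rational curves. Assign them the *types* $1,2,3,4,1,2,\dots$ in the direction of $r$, with the three lines having type $1$.
3. Blow up the $3d$ points in the orbit of $[0:1:2]$. These exceptional curves have type $0$.

Let $\mathcal C\subset S$ be the union of the curves of types $0,\dots,4$. Each type is a single $G$-orbit of disjoint curves. The pairs of types that meet are $01,12,23,34,41$, and we call these *adjacent*. Adjacent types have opposite parity.

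The curves of degree $d$ through the points of step 1 give a base-point-free linear system. It embeds the torus and has degree zero on exactly the components of $\mathcal C$. We obtain an equivariant contraction $S\to S'$ of $\mathcal C$ to a point, with $S'$ projective. In particular, the intersection form on $\mathcal C$ is negative definite. So for a sufficiently divisible $n_0\ge2$ there are $G$-invariant divisors $L_0,L_1$ supported on $\mathcal C$ such that, for $C$ of type $i$,
$$L_p\cdot C=\begin{cases}0& i\equiv p \pmod 2,\\ n_0&\text{otherwise.}\end{cases}$$

The group $T$ acts freely on $E\times S$. Each element of $G\smallsetminus T$ has three fixed points on $S$, all in the torus. Hence $G$ acts freely near $E\times\mathcal C$, and $(E\times S)/G$ has nine singular points, each of type $\frac13(1,1,2)$. Let $W$ be its functorial projective resolution. The curves of type $i$ give a smooth ruled surface $Z_i\subset W$, and $L_0,L_1$ descend to $W$.

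Consider the bundle $\mathbb P_W$ of rank one quotients of $\mathcal O(L_0)\oplus\mathcal O(L_1)$. Embed $Z_i$ in the section given by the quotient $\mathcal O(L_p)$ with $p\equiv i \bmod 2$. The five embedded surfaces are disjoint. Define
$$X=X_d=\mathrm{Bl}_{Z_0\sqcup\dots\sqcup Z_4}\,\mathbb P_W ,$$
and let $\iota_i:P_i\to X$ be the exceptional divisors. Everything here is defined over $\overline{\mathbb Q}$.

**Lemma 4.1.** *The fourfold $X$ is rational, and $\dim H^*(X)$ is bounded independently of $d$. The groups $A^*(X)$ and $A^*(X\times X)$ inject into cohomology.*

*Proof.* The threefold $W$ is birational to a Severi–Brauer surface over the function field of $E/G\cong\mathbb P^1$. It is rational by Tsen's theorem, and hence so is $X$.

The bound holds because $\dim H^*(S)^T$, the nine resolution fibres and the Betti numbers of the $Z_i$ do not depend on $d$.

An iterated blow-up of $\mathbb P^3$ along points and smooth curves dominates $W$. So the Chow motive of $X$ is a summand of a sum of Tate twists of motives of curves. On products of two curves, algebraic and homological equivalence agree with rational coefficients. ∎

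### 4.2. The loop

Perform the same projective bundle construction and blow-up over $S$, and call the resulting threefold $Y$. Over a neighbourhood of $\mathcal C/G$ we have $X=(E\times Y)/G$, with $G$ acting freely.

Choose curves $C_0,\dots,C_4$ of types $0,\dots,4$, each meeting the next. Then $C_4$ meets $rC_1$. Let $F_i\subset Y$ be the exceptional divisor over $C_i$, and let $T_i\subset T$ be the stabilizer of $C_i$. The centre over $C_i$ has normal bundle $\mathcal O(C_i^2)\oplus\mathcal O(-n_0)$. So $F_i$, together with its normal bundle, is one of the surfaces of §3. We have
$$P_i=(E\times F_i)/T_i\longrightarrow E_i:=E/T_i,\qquad E_0=E/\langle 1/d\rangle\cong\mathcal E_d,\quad E_1=\dots=E_4=E/E[d].$$

For adjacent $i,j$, let $I_{ij}\subset E_i\times E_j$ be the image of $Z_i\cap Z_j\subset W$. Then $I_{01}$ is the graph of the quotient isogeny $\psi:E_0\to E_1$, of degree $d$. The curves $I_{12},I_{23},I_{34}$ are diagonals, and $I_{41}$ is the graph of $\bar\rho$. Composing these correspondences along the path $0,1,2,3,4,1,0$ gives
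$$\Theta=\{(p,p')\in E_0\times E_0:\ \psi(p')=\bar\rho\,\psi(p)\}.$$
This correspondence has bidegree $(d,d)$ and acts on $H_1(E_0)$ by $d\bar\rho$. Therefore
$$\Theta-\Theta^t=\pm D\ \text{ in }A^1(E_0\times E_0),\qquad \Theta\cdot(\text{diagonal})=\deg\big((1-\bar\rho)\psi\big)=3d.\tag{3}$$

### 4.3. Curve classes

Let $W'$ be obtained from $(E\times S')/G$ by resolving the same nine points. The map $W\to W'$ contracts exactly the rulings of the $Z_i$. Pull back to $X$ the following divisor classes:

- an ample class $h$ on $S'/G$;
- an ample class $H'$ on $W'$;
- twice an ample class on $W$, denoted $H$;
- the class $\xi=c_1(\mathcal O(1))$ on $\mathbb P_W$.

**Lemma 4.2.** *Let $C\subset X$ be an irreducible curve with $h\cdot C=0$. Then $\xi\cdot C\ge0$, and the following hold.*

1. *If $\xi\cdot C=0$ and $C$ meets $P_i$, then $C\subset P_i$.*
2. *If $\xi\cdot C=H'\cdot C=0$, then $C$ lies in a fibre of some $P_i\to E_i$.*
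3. *If $\xi\cdot C=1$ and $H'\cdot C=0$, then $C$ lies in a fibre of $X\to W$.*

*Proof.* The image of $C$ in $S/G$ is a point or a component of $\mathcal C/G$. So $L_0$ and $L_1$, and hence $\xi$, have nonnegative degree on $C$.

Over a component of $\mathcal C$, the projective bundle is $\mathbb P(\mathcal O\oplus\mathcal O(n_0))$. Its negative section is the centre of the blow-up and has $\xi$-degree zero. Its fibres have degree one, and all its other irreducible curves have degree at least $n_0\ge2$.

For (1), lift $C$ to $E\times Y$. Its image in the projective bundle over $S$ meets a centre, and is either a point or a negative section. So the image lies in that centre. For (2) and (3), note that the image of $C$ in $W$ is a point or a ruling, and apply the preceding paragraph. ∎

Let $k=\overline{\mathbb Q(q_0,\dots,q_4)}$, $K=k((Q))$ and $R=K[[\varepsilon,\eta]]$, with maximal ideal $\mathfrak m=(\varepsilon,\eta)$. Give an effective class $\beta$ the weight
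$$\mathbf q^\beta=\varepsilon^{\xi\cdot\beta}\,\eta^{H'\cdot\beta}\,Q^{H\cdot\beta}\prod_iq_i^{-P_i\cdot\beta}\quad\text{if }h\cdot\beta=0,\qquad \mathbf q^\beta=0\quad\text{otherwise.}$$
This weight is multiplicative. In a Gromov–Witten series for fixed $(g,n)$, only finitely many classes contribute to each monomial in $\varepsilon,\eta,Q$. Indeed, the exponents bound the image of $\beta$ in $\mathbb P_W$, and the virtual dimension then bounds $-\sum P_i\cdot\beta$.

Pull-back to $E\times F_i$ identifies $H^*(P_i)$ with $H^*(E_i)\otimes H^*(F_i)$. Write curve classes on $P_i$ as $(m,\gamma)$, where $m$ is the degree over $E_i$ and $\gamma\in H_2(F_i)$. On the classes $(0,\gamma)$, our weight is that of §3, with $q=q_i$ and with $s$ a positive even power of $Q$. In particular $\sqrt s\in K$.

**Lemma 4.3.** *For $\gamma\neq0$, the stable maps to $P_i$ of class $(m,\gamma)$ form an open and closed substack of the stack of stable maps to $X$. Integrals of evaluation classes over its virtual class equal the corresponding integrals for $E_i\times F_i\subset E_i\times Y_{a,b}$.*

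*Proof.* The class has negative degree on $P_i$, so by Lemma 4.2(1) every stable map to $X$ in this class lands in $P_i$. The bundle $f^*\mathcal O(P_i)$ has nonpositive degree on all components and negative degree on at least one, so it has no sections. The stack structures therefore agree, and the virtual class is
$$e(R^1\pi_*f^*\mathcal O(P_i))\cap[\overline M_{g,n}(P_i,(m,\gamma))]^{\rm vir}.$$
The group $T_i$ acts on $\mathcal O(-a)\oplus\mathcal O(-b)$ through a three-dimensional torus. So $P_i$, with its normal bundle, is associated with a triple of torsion line bundles on $E_i$. Deform this triple to the trivial one in $\mathrm{Pic}^0(E_i)^3$ and use deformation invariance. ∎

## 5. Quantum cohomology of $X$

Let $V=H^*(X;R)$, with Poincaré pairing $(\,,)$ and quantum product $*$. Write $\langle\cdots\rangle_g$ for genus $g$ invariants summed with the weights $\mathbf q^\beta$. Define the *elliptic tail* $t\in V$, and operators $B(y,y')$ for even $y,y'\in V$, by
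$$(t,v)=\langle v\rangle_1,\qquad (B(y,y')v,v')=\langle y,y',v,v'\rangle_0 .$$

### 5.1. Idempotents from elliptic tails

Let $M_i=\iota_{i*}H^*(P_i)$. By Lemma 4.2(1), modulo $\varepsilon$ each $M_i$ is an ideal, and $M_i*M_j=0$ for $i\ne j$.

Now work modulo $\mathfrak m$. By Lemma 4.2(2), the induced product on $V/\sum M_i$ is the cup product. If $\iota_i^*y=\sum\alpha'\otimes c$, then Lemma 4.3 and the product formula give
$$y*\iota_{i*}(\alpha\otimes v)=\sum\iota_{i*}\big(\alpha'\alpha\otimes(c\circ v)\big).\tag{4}$$
Consequently the maps
$$\mu_{i\pm}:H^*(E_i;K)\to V/\mathfrak mV,\qquad\alpha\mapsto\iota_{i*}(\alpha\otimes u_\pm),$$
are multiplicative, and their images are ideals. They multiply the Poincaré pairing by $\theta_{i\pm}\ne0$, so they are injective.

We will need two genus one invariants. Let $e=\iota_*u_\pm\in H^*(Y_{a,b})$. The degree zero part of the weighted class $\Omega^{Y_{a,b}}_{1,n}(e,\dots,e)$ is the trace of $e*$, which is $1$. The zero-cycles $\Omega^{E_i}_{1,1,0}(\mathrm{pt})$ and $\Omega^{E_i}_{1,11,1}(\mathrm{pt}^{\times11})$ have degrees $-\frac1{24}$ and $1$. Lemma 4.3 and the product formula therefore give
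$$\langle\mu_{i\pm}(\mathrm{pt})\rangle_1\equiv-\tfrac1{24}\pmod{\mathfrak m},\qquad \sum_\gamma \mathbf q^{(0,\gamma)}\big\langle\mu_{i\pm}(\mathrm{pt})^{\otimes11}\big\rangle_{1,(1,\gamma)}=1.\tag{5}$$
The terms with $\gamma=0$ vanish for both $X$ and $E_i\times Y_{a,b}$. In the first formula, such a term integrates $c_3$ against a class supported on a surface. In the second, the insertions exceed the virtual dimension $11$.

**Lemma 5.1.** *The nonzero eigenvalues of $t*$ on $V/\mathfrak mV$ are the ten elements $\lambda_{i\pm}=-1/(24\theta_{i\pm})$. No ratio of two of them with different indices is a root of unity. The generalized eigenspace of $\lambda_{i\pm}$ is the image of $\mu_{i\pm}$.*

*Proof.* Modulo $\mathfrak m$, the class $t$ is $-c_3(X)/24$ plus an element of $\sum M_i$, so it is nilpotent for the cup product. Hence $t*$ is nilpotent on $V/\sum M_i$ and, by (4), on each $\iota_{i*}(H^*(E_i)\otimes\ker N)$.

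On the image of $\mu_{i\pm}$, it acts as multiplication by an even class $\lambda+\lambda'\mathrm{pt}$ of $E_i$. By (5),
$$-\tfrac1{24}=(t*\mu_{i\pm}(\mathrm{pt}),1)=\lambda\,\theta_{i\pm}.$$
The ratio $\lambda_{i+}/\lambda_{i-}$ was treated at the end of §3. By (2), the leading $Q$-coefficient of $\lambda_{i\pm}$ is a nonzero algebraic number times a positive power of $q_i$. The $q_i$ are algebraically independent, which handles the other ratios. ∎

From now on, write $\mu_i=\mu_{i+}$. By Hensel's lemma applied to the characteristic polynomial of $t*$, the elements $\mu_i(1)$ lift to orthogonal idempotents $e_i\in V$. **Each $e_i$ is a quantum polynomial in $t$ over $R$, of degree less than $\dim H^*(X)$.**

The operator $P_i*$ is invertible on $e_iV$, because it is so modulo $\mathfrak m$. Modulo $\varepsilon$, the image of $e_i$ in $V/M_i$ is an idempotent divisible by $\eta$, and hence is zero. Therefore
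$$e_iV\subset M_i\quad\text{and}\quad P_j*e_i=0\ \ (j\ne i)\qquad\text{modulo }\varepsilon.\tag{6}$$

### 5.2. Passing between adjacent divisors

Define $U_{ji}(v)=e_j*B(e_i,e_i)(e_i*v)$.

**Proposition 5.2.** *For adjacent $i,j$, the operator $U_{ji}$ is divisible by $\varepsilon$. For some $c\in K^\times$,*
$$\big(\varepsilon^{-1}U_{ji}\,\mu_i(\alpha),\ \mu_j(\alpha')\big)\equiv c\int_{I_{ij}}\alpha\times\alpha'\pmod{\mathfrak m}.$$

*Proof.* **Step 1: reduction to divisor insertions.** Let $L_y$ denote quantum multiplication by $y$, and put $[y,y']=L_{e_j}B(y,y')L_{e_i}$. Differentiating the associativity of the big quantum product in the direction $y$ gives
$$[y,y'*y'']=[y,y']L_{y''}+L_{y'}[y,y''].$$
Comparing the products $y'*e_i$ and $e_i*y'$ yields $[y,y']=[y,e_i]L_{y'}-L_{y'}[y,e_i]$. Apply this twice, writing $U=U_{ji}=[e_i,e_i]$:
$$[P_i,P_j]=UL_{P_i}L_{P_j}-L_{P_i}UL_{P_j}-L_{P_j}UL_{P_i}+L_{P_i}L_{P_j}U.\tag{7}$$

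By the divisor axiom,
$$(B(P_i,P_j)v,v')=\sum_{\beta\ne0}\mathbf q^\beta(P_i\cdot\beta)(P_j\cdot\beta)\langle v,v'\rangle_{0,\beta}.\tag{8}$$
Every curve contributing to (8) meets both $P_i$ and $P_j$. So (8) is divisible by $\varepsilon$, by Lemma 4.2(1).

By (6), only the third term on the right of (7) survives modulo $\varepsilon$. Since $P_i*$ and $P_j*$ are invertible on $e_iV$ and $e_jV$ respectively, $U$ is divisible by $\varepsilon$. The other three terms are then divisible by $\varepsilon^2$. Finally, $P_i*$ acts on the image of $\mu_i$ by a nonzero scalar, and likewise for $j$. So it suffices to prove the stated formula with $B(P_i,P_j)$ in place of $U_{ji}$.

**Step 2: the correspondence.** Consider a genus zero map contributing to the coefficient of $\varepsilon^1\eta^0$ in (8). It lies over $\mathcal C/G$, so it lifts to $E\times Y$, and the lift is constant in $E$. By Lemma 4.2, the lift has exactly one component of $\xi$-degree one. That component lies over an intersection point of curves $C,C'\subset S$ of types $i,j$. Every other nonconstant component lies in one of the corresponding exceptional divisors $F,F'$.

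The fibre of $Y\to S$ over $C\cap C'$ is a chain $\ell\cup\ell_0\cup\ell'$, with $\ell\subset F$ and $\ell'\subset F'$. The component of degree one is $\ell_0$. Since $C$ and $C'$ are transverse, the two blow-ups twist complementary summands of the trivial normal bundle of the original fibre. Thus $\ell_0$ has normal bundle $\mathcal O(-1)^{\oplus2}$.

The group $G$ acts transitively on the pairs $(C,C')$. The moduli space for $X$ is the quotient by $G$ of the product of $E$ with the corresponding moduli spaces for $Y$, compatibly with virtual classes. So the coefficient we want is $\int_{I_{ij}}\alpha\times\alpha'$ times a nonzero constant times
$$c'=\sum_{\gamma,\gamma'}\mathbf q^{\gamma}\mathbf q^{\gamma'}(F\cdot\beta)(F'\cdot\beta)\,\langle\iota_*u,\iota'_*u'\rangle^Y_{0,\beta},\qquad\beta=\ell_0+\gamma+\gamma' .$$
Here $\gamma,\gamma'$ run over effective classes on $F,F'$, and $u,u'$ are the elements $u_+$ for these two surfaces.

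**Step 3: $c'\ne0$.** If $x\cdot\gamma=0$, the curves in class $\beta$ meet $F$ only inside the single ruling $\ell$. Insertions from $xH^*(F)$ can be moved off this ruling, so they contribute zero. The same holds for $F'$.

By (2), the polar part of $u$ lies in $s^{-1/2}xH^*(F)$. If $x\cdot\gamma>0$, then $s$ divides $\mathbf q^\gamma$. Hence $c'\in k[[Q]]$, and its constant term comes only from the classes $\beta=\ell_0+m\ell+m'\ell'$ with $m,m'\geq 0$.

For these classes, only the components of $u$ and $u'$ of complex degree at most one contribute, since $\mathrm{pt}\in xH^*(F)$. The dimension constraint is
$$m+m'=\deg u+\deg u'\le2 .$$
The factor $(F\cdot\beta)(F'\cdot\beta)=(1-m)(1-m')$ removes the cases $m=1$ and $m'=1$. If $(m,m')=(0,2)$, then $\deg u=1$, but the curves meet $F$ in one fixed point, so the invariant vanishes. The case $(2,0)$ is symmetric.

Only the rigid curve $\ell_0$ remains. It contributes the product of the $H^0$-components of $u$ and $u'$, whose constant term is $1/(4q_iq_j)\neq0$. ∎

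Now go round the loop. Put
$$\Xi=U_{01}U_{14}U_{43}U_{32}U_{21}U_{10},$$
and regard it as an element of $e_0V\otimes e_0V$ by means of the pairing. Let $v_0\in e_0V$ be its image under the quantum product. Both are built from algebraic correspondences. By Lemma 4.1, they are well-defined elements of $A^*(X^2)\otimes R$ and $A^*(X)\otimes R$, and can be computed in cohomology. Proposition 5.2 and (3) give, for some $c\in K^\times$,
$$\varepsilon^{-6}\Xi\equiv c\,(\mu_0\times\mu_0)(\Theta),\qquad\varepsilon^{-6}v_0\equiv3dc\,\mu_0(\mathrm{pt})\pmod{\mathfrak m}.\tag{9}$$

## 6. Proof of Theorem A

Let $\varphi:A^6(\overline M_{1,11})\to\mathbb Q$ be a linear map with $\varphi(\mathfrak z_d)\ne0$. Extend it by zero to the other codimensions. For $\alpha\in A^*(X^{11})\otimes R$, put
$$\{\alpha\}=\sum_\beta\mathbf q^\beta\,\varphi\big(\mathrm{Alt}\,\Omega^X_{1,11,\beta}(\alpha)\big)\in R .$$

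**Proposition 6.1.** $\{\Xi^{\times5}\times v_0\}\ne0$.

*Proof.* By (9), the insertion is divisible by $\varepsilon^{36}$. We compute the coefficient of $\varepsilon^{36}$, to which only classes with $\xi\cdot\beta=0$ contribute. By (6), the class $\varepsilon^{-6}v_0$ is, modulo $\varepsilon$, the push-forward of an even class on $P_0$. All such classes are algebraic. By Lemma 4.2(1), only classes $(m,\gamma)$ of curves in $P_0$ contribute. The weight of such a class is $(\eta^{\delta}Q^{\delta'})^m\,\mathbf q^{(0,\gamma)}$, for fixed $\delta>0$ and $\delta'$.

The classes with $m=0$ contribute nothing, whatever the insertion. For constant maps, evaluation factors through the small diagonal, so $\mathrm{Alt}$ kills the result. For $\gamma\ne0$, it factors through the eleventh fibre power of $P_0\to E_0$. By the projective bundle theorem, $A^*$ of this fibre power is $A^*(E_0)\otimes H^*(F_0)^{\otimes11}$. Since $\dim H^*(F_0)=4<11$, it is killed by $\mathrm{Alt}$.

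The coefficient of $\varepsilon^{36}\eta^\delta$ therefore comes only from $m=1$, with the insertions (9). The term $\gamma=0$ vanishes, because the insertions exceed the virtual dimension $11$. For $\gamma\ne0$, the insertion restricts on $P_0^{11}$ to a nonzero constant times
$$(\Theta^{\times5}\times[0])\otimes(Nu_+)^{\times11}.$$

Cap the virtual classes with $(Nu_+)^{\times11}$, sum over $\gamma$ with weights $\mathbf q^{(0,\gamma)}$, and push forward to the irreducible $11$-fold $\overline M_{1,11}(E_0,1)$. The result is a multiple of the fundamental class plus cycles of smaller dimension. The multiple is found by imposing eleven point conditions, so it equals $1$ by (5). After intersection with $\Theta^{\times5}\times[0]$, the smaller cycles have codimension greater than six in $\overline M_{1,11}$, and $\varphi$ kills them.

So the coefficient of $\varepsilon^{36}\eta^\delta$ is a nonzero multiple of
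$$\varphi\big(\mathrm{Alt}\,\Omega^{E_0}_{1,11,1}(\Theta^{\times5}\times[0])\big).$$
Under $\mathrm{Alt}$, each factor $\Theta$ may be replaced by $\frac12(\Theta-\Theta^t)$. By (3), the displayed number is $\pm2^{-5}\varphi(\mathfrak z_d)\ne0$. ∎

We now remove the insertions. A *test graph* is a stable graph $\Gamma$ without legs, with a distinguished vertex of genus one and valence eleven whose half-edges are numbered. There are finitely many test graphs of each genus $g$. Define
$$\Phi_\Gamma:A^*(\overline M_g)\to A^6(\overline M_{1,11})$$
as follows: pull back along the gluing map of $\Gamma$, push forward to the distinguished factor, apply $\mathrm{Alt}$, and take the part of codimension six.

We use Schmidt's uniform form of the Skolem–Mahler–Lech theorem [Schm]. It says that the zero set of a complex linear recurrence sequence is a union of single integers and arithmetic progressions, whose total number is bounded in terms of the order alone. It holds over any field of characteristic zero, since finitely generated subfields embed in $\mathbb C$.

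**Proposition 6.2.** *There is an integer $N_0$, independent of $d$ and $\varphi$, such that for all but at most $N_0$ values of $g\geq2$ there are a class $\beta$ and a test graph $\Gamma$ of genus $g$ with*
$$\varphi\big(\Phi_\Gamma(\Omega^{X_d}_{g,\beta})\big)\ne0 .$$

*Proof.* Expand every $e_i$ as a polynomial in $t$. Terms containing $B(1,\cdot)$ vanish, and factors $1*$ may be omitted. This writes $\Xi^{\times5}\times v_0$ as a finite $R$-linear combination of terms $\Xi_1\times\dots\times\Xi_5\times v$.

Each term is obtained by contracting copies of $t$, $*$ and $B$ along diagonals. These are the contributions of vertices of types $(g,n)=(1,1)$, $(0,3)$ and $(0,4)$, integrated over their moduli of curves. Attach the eleven free ends to a vertex of genus one. The result is a test graph $\Gamma$, whose genus is bounded independently of $d$ by Lemma 4.1.

Replacing $v$ by $t^{*n}*v$ adds $n$ elliptic tails and gives a test graph $\Gamma(n)$ of genus $g(\Gamma)+n$. The splitting axiom says
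$$\{\Xi_1\times\dots\times\Xi_5\times(t^{*n}*v)\}=\sum_\beta\mathbf q^\beta\,\varphi\big(\Phi_{\Gamma(n)}(\Omega^X_{g(\Gamma)+n,\beta})\big).\tag{10}$$

For $y$ in the subalgebra $R[t]\subset V$, let $\mathcal L_g(y)$ be the sum of the quantities $\{\Xi_1\times\dots\times\Xi_5\times(y*v)\}$, with their coefficients, over the terms with $g(\Gamma)=g$. Since $e_0*v_0=v_0$, Proposition 6.1 gives $\sum_g\mathcal L_g(e_0)\ne0$. Choose $g_*$ with $\mathcal L_{g_*}(e_0)\neq0$, and put $a_n=\mathcal L_{g_*}(t^{*n})$. By (10), the conclusion holds in genus $g_*+n$ whenever $a_n\ne0$.

For $n\ge\dim H^*(X)$ we have $a_n=\sum_\lambda p_\lambda(n)\lambda^n$. Here the $p_\lambda$ are polynomials, and $\lambda$ runs over the nonzero eigenvalues of $t*$ in an algebraic closure of the fraction field of $R$. This is a linear recurrence sequence of order at most $\dim H^*(X)$.

Since $\mathcal L_{g_*}(e_0)\ne0$, we have $p_\lambda\ne0$ for some $\lambda$ lifting $\lambda_{0+}$. Reducing modulo $\mathfrak m$ and applying Lemma 5.1 shows that no other eigenvalue differs from $\lambda$ by a root of unity. Hence $a_n$ does not vanish on any infinite arithmetic progression. Schmidt's theorem and Lemma 4.1 now bound the number of zeros independently of $d$ and $\varphi$. Since $g_*$ is also bounded, the proposition follows. ∎

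*Proof of Theorem A.* (1) By Theorem B, for all but finitely many $d$ the class $\mathfrak z_d$ lies outside the finite-dimensional image of $R^6(\overline M_{1,11})$. Choose $\varphi$ vanishing on that image, with $\varphi(\mathfrak z_d)\ne0$. Pull-backs of tautological classes along gluing maps are sums of products of tautological classes [GP2, Appendix A]. So every $\varphi\circ\Phi_\Gamma$ vanishes on tautological classes, and Proposition 6.2 gives the claim.

(2) Suppose that the span is finite-dimensional for $N_0+1$ values of $g$. The images of these spans under the finitely many relevant maps $\Phi_\Gamma$ lie in a finite-dimensional subspace $\mathcal U\subset A^6(\overline M_{1,11})$. By Theorem B, some $\mathfrak z_d$ is not in $\mathcal U$. A functional $\varphi$ that vanishes on $\mathcal U$ but not on $\mathfrak z_d$ contradicts Proposition 6.2.

Finally, let $g$ be odd. The class $\Omega^{\mathbb P^1}_{g,(g-1)/2}$ has codimension zero, and by the splitting axiom it equals $2^g[\overline M_g]$. By the product formula, $2^{gm}\Omega^{X_d}_{g,\beta}$ is the push-forward of a virtual class for $X_d\times(\mathbb P^1)^m$. This proves the last assertion. ∎

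## References

[ACV] J. Achter, S. Casalaina-Martin, C. Vial, *On the image of the second $\ell$-adic Bloch map*, in Rationality of Varieties, Progr. Math. 342 (2021).

[Ba] A. Bayer, *Semisimple quantum cohomology and blowups*, Int. Math. Res. Not. 2004, no. 40.

[Be1] K. Behrend, *Gromov–Witten invariants in algebraic geometry*, Invent. Math. 127 (1997).

[Be2] K. Behrend, *The product formula for Gromov–Witten invariants*, J. Algebraic Geom. 8 (1999).

[BM] K. Behrend, Yu. Manin, *Stacks of stable maps and Gromov–Witten invariants*, Duke Math. J. 85 (1996).

[BDLP] M. Bertolini, H. Darmon, D. Lilienfeldt, K. Prasanna, *Generalised Heegner cycles and the complex Abel–Jacobi map*, Math. Z. 298 (2021).

[Bl] S. Bloch, *Torsion algebraic cycles and a theorem of Roitman*, Compositio Math. 39 (1979).

[C] D. Cox, *Primes of the Form $x^2+ny^2$*, Wiley, 1989.

[FP] C. Faber, R. Pandharipande, *Relative maps and tautological classes*, J. Eur. Math. Soc. 7 (2005).

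[GI] E. González, H. Iritani, *Seidel elements and mirror transformations*, Selecta Math. 18 (2012).

[GP1] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).

[GP2] T. Graber, R. Pandharipande, *Constructions of nontautological classes on moduli spaces of curves*, Michigan Math. J. 51 (2003).

[HS] D. Holmes, R. Schwarz, *Logarithmic intersections of double ramification cycles*, Algebr. Geom. 9 (2022).

[LP] M. Levine, R. Pandharipande, *Algebraic cobordism revisited*, Invent. Math. 176 (2009).

[Li] D. Lilienfeldt, *Heegner cycles in Griffiths groups of Kuga–Sato varieties*, arXiv:2107.06731.

[Ma] Yu. Manin, *Periods of parabolic forms and $p$-adic Hecke series*, Math. USSR-Sb. 21 (1973).

[MaR] D. Maulik, D. Ranganathan, *Gromov–Witten theory, degenerations, and the tautological ring*, arXiv:2510.04779.

[MT] D. McDuff, S. Tolman, *Topological properties of Hamiltonian circle actions*, Int. Math. Res. Pap. 2006.

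[MoR] S. Molcho, D. Ranganathan, *A case study of intersections on blowups of the moduli of curves*, Algebra Number Theory 18 (2024).

[P] R. Pandharipande, *Open problems (for AGNES)*, arXiv:1004.3259.

[RU] D. Ranganathan, A. Urundolil Kumaran, *Logarithmic Gromov–Witten theory and double ramification cycles*, J. Reine Angew. Math. 809 (2024).

[Schm] W. M. Schmidt, *Zeros of linear recurrence sequences*, Publ. Math. Debrecen 56 (2000).

[Scho] C. Schoen, *Complex multiplication cycles on elliptic modular threefolds*, Duke Math. J. 53 (1986).
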